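\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\Disj}{Disj}
\DeclareMathOperator{\slices}{slices}
\DeclareMathOperator{\KL}{KL}

\title{A Fourth-Root Bound for Tolerant Junta Testing\\
and Agnostically Learning Conjunctions}
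\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Patel and Servedio found parallel algorithms, both with exponent $1/3$,
for tolerantly testing juntas and agnostically learning conjunctions. We derive
algorithms for both problems from one theorem about set disjointness, and lower
the exponent to $1/4$.
\begin{itemize}
\item The distance from a Boolean function to the nearest $k$-junta can be
estimated to within $\pm\eps$ with $\exp(O(k^{1/4}\log^4(k/\eps)))$ adaptive
classical queries.
\item Conjunctions over $n$ variables can be agnostically learned under any
distribution, to excess error $\eps$, in time $\exp(O(n^{1/4}\log^4(n/\eps)))$.
It follows that polynomial-size DNF formulas are PAC learnable in time
$2^{\tilde O(n^{1/4})}$, which improves the $2^{\tilde O(n^{1/3})}$ bound of
Klivans and Servedio.
\end{itemize}
The common ingredient is a protocol with polylogarithmic communication that
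accepts every intersecting pair of subsets of $[n]$ with probability at least
$1/(2\sqrt n)$, and almost never accepts a disjoint pair when one of the two
sets is drawn from a known distribution.
\end{abstract}

\section{Introduction}

\begin{quote}
Only connect!

\hfill --- E.~M.~Forster, \emph{Howards End}
\end{quote}

Noise can turn an easy problem about Boolean functions into a hard one.
Conjunctions are learnable in polynomial time from clean examples, and
$k$-juntas are testable with about $k\log k$ queries. The noise-tolerant
versions of these tasks, \emph{agnostic learning} and \emph{tolerant testing},
have exponential upper bounds and much weaker lower bounds.

For tolerant junta testing with a constant gap, De, Mossel and Neeman
\cite{DMN} gave a $2^k\poly(k)$-query algorithm. Iyer, Tal and Whitmeyer
\cite{ITW} reduced this to $2^{\tilde O(\sqrt k)}$. Nadimpalli and Patel
\cite{NP} reached the same bound non-adaptively, where it is optimal. Chen,
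Patel and Servedio \cite{CPS} then used adaptivity to obtain
$2^{\tilde O(k^{1/3})}$, which to our knowledge is the best bound to date (see
the recent account in \cite{TY}). The best lower bound for gap $\eps$ is
$k^{\Omega(\log(1/\eps))}$ \cite{CP}.

For agnostically learning conjunctions, the $2^{\tilde O(\sqrt n)}$ running
time of $L_1$ polynomial regression \cite{KKMS} was improved to
$2^{\tilde O(n^{1/3})}$ in \cite{CPS} and by Diakonikolas, Kane and Ren
\cite{DKR}. This matches the time needed by the DNF learner of Klivans and
Servedio \cite{KS}, which has stood since 2001.

\medskip
\noindent{\bf Our work.}
The authors of \cite{CPS} observed that the Fourier spectrum plays the same
role in testing that the example distribution plays in learning. We trace this
analogy to one matrix. A conjunction is true on an example when its literals
avoid those that the example falsifies. A Fourier coefficient contributes to a
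junta when its index set avoids the discarded variables. In both cases we need
to approximate \emph{set disjointness} when one of the two sets is random. We
construct such an approximation and use it for both problems.

\subsection{Our results: Fourth-root algorithms for testing and learning}

Throughout, $0<\eps<1/2$, and algorithms succeed with probability at least
$2/3$. We write $\J_k$ for the class of Boolean $k$-juntas.

\begin{theorem}\label{thm:test}
There is a classical algorithm that, given query access to
$f:\bits^n\to\bits$, estimates $\dist(f,\J_k)$ to within $\pm\eps$ using
$\exp(O(k^{1/4}\log^4(k/\eps)))$ queries, for any $n$.
\end{theorem}

In particular, $(\eps_1,\eps_2)$-tolerant testing has this query complexity
with $\eps=\eps_2-\eps_1$. As in \cite{CPS}, only queries are counted. The next
two results bound running time.

\begin{theorem}\label{thm:learn}
Conjunctions over $\bits^n$ can be agnostically learned under any distribution,
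to excess error $\eps$, in time $\exp(O(n^{1/4}\log^4(n/\eps)))$.
\end{theorem}

\begin{corollary}\label{cor:dnf}
DNF formulas with $s$ terms over $\bits^n$ can be PAC learned under any
distribution, to error $\eps$, in time
$\exp(O(n^{1/4}\log^4(ns)))\cdot\poly(1/\eps)$.
\end{corollary}

\subsection{Discussion}

\begin{remark}[Disjointness under product distributions]
The distributional communication complexity of disjointness under the hardest
product distribution is $\Theta(\sqrt n)$ \cite{BFS,BGK}. The closest precedent
for our exponent is the result of Bottesch, Gavinsky and Klauck \cite{BGK} that
the corresponding quantum complexity is $\tilde\Theta(n^{1/4})$ for constant
error. From their work we take the plan of reducing to about $\sqrt n$
candidates and then gaining a square root. Our applications need
inverse-polynomial error at polylogarithmic cost, a guarantee for every value
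of the second set, and an efficient construction. We obtain these from a
different protocol, and our proofs do not rely on theirs.
\end{remark}

\begin{remark}[Sign-rank]
Razborov and Sherstov \cite{RS} showed that any fixed feature space in which
polynomial-size DNFs are halfspaces has dimension $2^{\Omega(n^{1/3})}$.
Corollary~\ref{cor:dnf} is consistent with this because our features depend on
the distribution. Patel \cite{Pat} recently used \cite{CPS,DKR} to beat the
same bound for a subclass of DNFs.
\end{remark}

\begin{remark}[What remains open]
One would like a tester with quasi-polynomially many queries, and we neither
achieve this nor rule it out. Section~\ref{sec:test} turns any improvement of
the dimension bound in Corollary~\ref{cor:features} into a better tester.
However, a bound of $2^{n^{o(1)}}$ there would have a further consequence.

Suppose inner product on $K$ bits has an Arthur--Merlin communication protocol
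of cost $c$. After amplifying and fixing the public coins, it agrees on $99\%$
of inputs with a union of $n=2^{O(c)}$ rectangles. Up to negation, such a union
is an instance of disjointness on $[n]$. A rank-$R$ approximation of that
instance with mean squared error $0.01$ gives a matrix of rank at most $R+1$
within root mean square distance $0.4$ of the Hadamard matrix. The singular
values of the latter are all equal, so $R+1\ge0.84\cdot2^K$. Thus
$R=2^{n^{o(1)}}$ would give $c=\omega(\log K)$. As far as we know, no
super-logarithmic Arthur--Merlin lower bound has been proved for an explicit
function.
\end{remark}

\section{Technical Overview}

\subsection{Overview of the disjointness protocol}

Alice holds $S\sim\mu$ and Bob holds $V$. They share a vector $u\ge0$ of norm
about $1$, initially uniform. They aim to accept with probability about $u_i$
whenever $i\in S\cap V$. A player can \emph{compress} if, on his or her own
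set, $u$ is dominated by $0.99$ times an average of unit vectors from a short
public list. That player samples one of these vectors, and it replaces $u$. The
factor $0.99$ means that $O(\log n)$ rounds suffice.

If neither player can compress, they accept. To justify this we use linear
programming duality. An incompressible set supports a vector $z$ that is well
correlated with $u$ and has inner product at most $1$ with every listed vector.
For a suitable list, the high moments of these vectors behave as though the
vectors had unit length. Two unit vectors close to $u$ cannot have disjoint
supports, and the moments are enough to recover this conclusion with high
probability. This step uses the positivity argument of Kelley and Meka
\cite{KM} (see \cite{KLM} for its matrix form).

\subsection{Overview for agnostically learning conjunctions}

The acceptance probability of the protocol is a matrix of quasi-polynomial
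rank. It is at least $1/(2\sqrt n)$ on intersecting pairs and is nearly zero on
most disjoint pairs. A Chebyshev polynomial of degree $\tilde O(n^{1/4})$
separates the two cases. This gives $2^{\tilde O(n^{1/4})}$ features whose span
approximates every conjunction under $\mu$, and we run $L_1$ regression on
them.

\subsection{Overview of tolerant junta testing}

Here $\mu$ should be the Fourier spectrum of the input, which we can neither
see nor sample. We instead keep a guess for it. For that guess, we approximate
the projection onto every set of $k$ variables by a combination of a few fixed
projections. The approximations are one-sided, so they yield \emph{upper
bounds} on all the junta correlations even when the guess is wrong. We then
measure the true correlation of the most promising set. If it is close to its
upper bound, we are done. Otherwise we have found a statistic that separates
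our guess from the true spectrum, and we make a multiplicative weights update.

\section{Preliminaries}

For sets $S,V,U$ let $\Disj(S,V)=\one[S\cap V=\emptyset]$ and
$\phi_U(S)=\one[S\subseteq U]$. For vectors and tensors, $\|\cdot\|$ is the
Euclidean norm of the entries. We assume $n\ge2$ and $0<\delta<1/2$.

\subsection{Preliminaries for agnostically learning conjunctions}

The learner receives independent examples $(x,y)\in\bits^n\times\{0,1\}$ from
an arbitrary distribution. It must output a hypothesis $h$ with
$\Pr[h(x)\ne y]\le\mathsf{opt}+\eps$, where $\mathsf{opt}$ is the least error
of a conjunction. Let $S(x)$ be the set of literals that $x$ falsifies, viewed
as a subset of $[2n]$. The conjunction of a set $V$ of literals is then
$\Disj(S(x),V)$.

\subsection{Preliminaries for tolerantly testing juntas}

Norms of functions on $\bits^n$ are taken under the uniform distribution. For
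$g:\bits^n\to[-1,1]$, let $E_Ug=\sum_{S\subseteq U}\hat g(S)\chi_S$ be the
average of $g$ over the coordinates outside $U$. The best Boolean junta on $U$
is the sign of $E_Ug$, so the $k$-junta correlation is
\[
\corr(g,\J_k)=\max_{|U|\le k}\|E_Ug\|_1 .
\]
For Boolean $f$ we have $\dist(f,\J_k)=(1-\corr(f,\J_k))/2$. A \emph{sampler}
for $g$ returns, on input $x$, a fresh random value in $[-1,1]$ with mean
$g(x)$. As in \cite{CPS}, we reduce the number of variables using coordinate
oracles.

\begin{fact}[{\cite[Corollary 4.7 and Theorem 4.10]{ITW}}, building on
\cite{DMN}]\label{fact:oracles}
Given $k,\eps,q$ and query access to $f:\bits^n\to\bits$, a randomized
procedure achieves the following with probability at least $0.9$. It implicitly
selects a set $Z$ of at most $\poly(k/\eps)$ coordinates such that $g=E_Zf$
satisfies
\[
\corr(f,\J_k)-2\eps\le\corr(g,\J_k)\le\corr(f,\J_k).
\]
It then answers $q$ adaptive calls to a sampler for $g$, regarded as a function
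on $\bits^{|Z|}$ up to renaming and negating coordinates. The expected number
of queries to $f$ is $q\cdot\poly(k/\eps,\log q)$.
\end{fact}

\section{A protocol for set disjointness}\label{sec:protocol}

The goal of this section is the following theorem. In it, $A(S,V)$ is the
acceptance probability of a protocol and $\pi$ ranges over transcripts.

\begin{theorem}\label{thm:protocol}
Let $\mu$ be a distribution on subsets of $[n]$ and let $t\ge2$ be even. For
some $L=\exp(O(t\log^2n))$ depending only on $n$ and $t$, there are at most $L$
pairs of functions $a_\pi,b_\pi:2^{[n]}\to[0,1]$ such that
$A(S,V)=\sum_\pi a_\pi(S)b_\pi(V)$ satisfies:
\begin{enumerate}
\item[(i)] $0\le A(S,V)\le1$ for all $S,V$;
\item[(ii)] $A(S,V)\ge1/(2\sqrt n)$ whenever $S\cap V\ne\emptyset$;
\item[(iii)] $\E_{S\sim\mu}[A(S,V)\Disj(S,V)]\le300\cdot3^{-t}$ for every $V$.
\end{enumerate}
The functions $a_\pi$ are specified by a string of $L$ bits, from which they
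can be evaluated in time $\poly(L)$. If $\mu$ is uniform on a list of $m$ sets,
this string can be computed in time $\poly(m,L)$.
\end{theorem}

\subsection{Setup for the protocol}

A \emph{weight vector} is obtained from a nonnegative unit vector in $\R^n$ by
rounding each entry up to a multiple of $1/(1000n)$. Its entries lie in $[0,1]$
and its norm lies in $[1,1.001]$. The rounding serves only to control bit
complexity. A \emph{dictionary} is a set of weight vectors that contains the
standard basis. Put $\theta=0.99$.

\begin{definition}
Fix a weight vector $u$ and a dictionary $\K$. A set $X\subseteq[n]$ is
\emph{compressible} if there are numbers $\lambda_v\ge0$, for $v\in\K$, with
\begin{equation}\label{eq:compress}
\sum_v\lambda_v\le\theta
\qquad\text{and}\qquad
\sum_v\lambda_vv_i\ge u_i\quad\text{for all }i\in X.
\end{equation}
\end{definition}

If $X$ is incompressible, then the least possible $\sum_v\lambda_v$ subject to
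the second condition is finite and exceeds $\theta$. By linear programming
duality and scaling, there is a \emph{certificate} $z\in\R^n$ with
\begin{equation}\label{eq:cert}
z\ge0,\qquad \operatorname{supp}(z)\subseteq X,\qquad \ip zu=\theta,\qquad
\ip zv\le1\quad\text{for all }v\in\K.
\end{equation}
Since $\K$ contains the standard basis, $\|z\|^2\le n$. Note also that an
incompressible set stays incompressible if the dictionary shrinks.

A certificate may be long, but a small dictionary can make it act like a unit
vector against any given tensor. Let $M$ be a real tensor indexed by
$[n]^\ell$. For a sequence $I\in[n]^j$ with $0\le j\le\ell$, let $N(I)$ be the
Euclidean norm of the entries of $M$ whose index begins with $I$. If $j<\ell$
and $N(I)>0$, then $(N(I,i)/N(I))_{i\in[n]}$ is a nonnegative unit vector. Let
$\slices(M)$ be the set of roundings of these vectors. It has at most $n^\ell$
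members.

\begin{lemma}\label{lem:slices}
If $z\ge0$ and $\ip zv\le1$ for all $v\in\slices(M)$, then
$|\ip M{z^{\otimes\ell}}|\le\|M\|$.
\end{lemma}

\begin{proof}
Since we rounded up, $\sum_iN(I,i)z_i\le N(I)$ for every $I$ of length less
than $\ell$. Hence $\sum_{I\in[n]^j}N(I)z_{I_1}\cdots z_{I_j}$ is nonincreasing
in $j$. It equals $\|M\|$ at $j=0$, and it is at least
$|\ip M{z^{\otimes\ell}}|$ at $j=\ell$.
\end{proof}

\subsection{Incompressible sets intersect}

\begin{lemma}\label{lem:dict}
For every distribution $\mu$, weight vector $u$ and even $t\ge2$, there is a
dictionary $\K$ with $|\K|\le n^{33t}$ such that every incompressible $V$
satisfies
\[
\Pr_{S\sim\mu}[S\text{ is incompressible and }S\cap V=\emptyset]\le3^{1-t}.
\]
\end{lemma}

\begin{proof}
Put $T=16t$ and $J=n^T$.

\medskip\noindent
\emph{Step 1: Bounding the $T$-th moment of Alice's certificates.}
Let $\K_0$ be the standard basis and let $\Sigma_0$ be the zero tensor of order
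$T$. For $j=1,\dots,J$, put $\K_j=\K_{j-1}\cup\slices(\Sigma_{j-1})$. Choose a
certificate $z_{S,j}$ for each $S$ in the support of $\mu$ that is
incompressible with respect to $\K_j$. Summing over these $S$, set
\[
\Delta_j=\sum_S\mu(S)\,z_{S,j}^{\otimes T},\qquad
\Sigma_j=\Sigma_{j-1}+\Delta_j .
\]
We have $\|\Delta_j\|^2\le n^T=J$, and Lemma~\ref{lem:slices} gives
$\ip{\Sigma_{j-1}}{\Delta_j}\le\|\Sigma_{j-1}\|$. Therefore
\[
\|\Sigma_j\|^2\le\|\Sigma_{j-1}\|^2+2\|\Sigma_{j-1}\|+J .
\]
By induction, $\|\Sigma_j\|^2\le7jJ\le9J^2$ for all $j\le J$. Let $\rho$ be the
measure that places mass $\mu(S)/J$ on $z_{S,j}$ for each chosen certificate.
Then
\begin{equation}\label{eq:moment}
\iint\ip z{z'}^T\,d\rho(z)\,d\rho(z')=\|\Sigma_J/J\|^2\le9 .
\end{equation}

\noindent
\emph{Step 2: The centered $t$-th moment is small.}
Let $\kappa=\theta^2/\|u\|^2$, so that $\kappa>0.978$. For a certificate $z$,
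put $y=z-\theta u/\|u\|^2$. By \eqref{eq:cert}, $y$ is orthogonal to $u$. Any
two certificates thus satisfy $\ip z{z'}=\kappa+\ip y{y'}$. Define
$M_\ell=\int y^{\otimes\ell}\,d\rho$, and observe that
\[
\iint\ip y{y'}^\ell\,d\rho\,d\rho=\|M_\ell\|^2\ge0
\qquad\text{for every }\ell\ge0.
\]
So every term in the binomial expansion of \eqref{eq:moment} is nonnegative.
Keeping only the term $\ell=t$ gives
\[
9\ge\binom{16t}{t}\kappa^{15t}\|M_t\|^2\ge16^t\kappa^{15t}\|M_t\|^2,
\qquad\text{so}\qquad
\|M_t\|\le3\cdot4^{-t}\kappa^{-7.5t}.
\]

\noindent
\emph{Step 3: Testing against Bob's certificate.}
Take $\K=\K_J\cup\slices(M_t)$. Its size is at most $n+Jn^T+n^t\le n^{33t}$.
Let $V$ be incompressible with respect to $\K$, with certificate $z_V$. By
Lemma~\ref{lem:slices},
\[
\int\ip y{z_V}^t\,d\rho=\ip{M_t}{z_V^{\otimes t}}\le\|M_t\| .
\]
Suppose that $S$ is in the support of $\mu$, is incompressible with respect to
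$\K$, and is disjoint from $V$. Then $z_{S,j}$ is defined for every $j$, and
$\ip{z_{S,j}}{z_V}=0$. The corresponding vectors $y$ all satisfy
$\ip y{z_V}=-\kappa$. Since $t$ is even, such an $S$ contributes
$\mu(S)\kappa^t$ to the integral, and all other contributions are nonnegative.
The total probability of these sets is therefore at most
\[
\kappa^{-t}\|M_t\|\le3\,(\kappa^{-8.5}/4)^t\le3\,(1.21/4)^t\le3^{1-t}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:protocol}}

Choose $D=O(\log n)$ with $\theta^D\le1/(2\sqrt n)$. The protocol is a tree of
depth $D$. Each node $\pi$ has a weight vector $u_\pi$ and a dictionary
$\K_\pi$, which determine the meaning of ``compressible'' at that node. The
weight vector at the root is the rounding of $(1,\dots,1)/\sqrt n$. At a node
$\pi$ the players act as follows, using private coins.

\begin{enumerate}
\item If $\pi$ has depth $D$, reject.
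\item Otherwise, if $S$ is compressible, Alice computes a solution $\lambda$ of
\eqref{eq:compress} by a fixed deterministic rule. With probability $\lambda_v$
she moves to the child $(\pi,\mathrm{Alice},v)$, whose weight vector is $v$.
With the remaining probability she rejects.
\item Otherwise, if $V$ is compressible, Bob does the same, using the children
$(\pi,\mathrm{Bob},v)$.
\item Otherwise, accept.
\end{enumerate}

The probability of reaching $\pi$ factors as $\alpha_\pi(S)\beta_\pi(V)$, where
both factors equal $1$ at the root. A move by Alice multiplies $\alpha$ by her
$\lambda_v$, taken to be zero if $S$ is incompressible. A move by Bob
multiplies $\alpha$ by $\one[S\text{ is incompressible}]$, and multiplies
$\beta$ by his $\lambda_v$, with the same convention.

We choose the dictionaries from the root down. Let $\mu_\pi$ be the
distribution proportional to $\mu(S)\alpha_\pi(S)$, or $\mu$ itself if this
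product vanishes identically. Let $\K_\pi$ be given by Lemma~\ref{lem:dict} for
$\mu_\pi$ and $u_\pi$. This choice does not depend on $V$. The tree has at most
$(2n^{33t})^{D+1}=\exp(O(t\log^2n))$ nodes. For nodes of depth less than $D$,
define
\[
a_\pi(S)=\alpha_\pi(S)\one[S\text{ is incompressible at }\pi],\qquad
b_\pi(V)=\beta_\pi(V)\one[V\text{ is incompressible at }\pi].
\]
Then $A(S,V)$ is the acceptance probability, which proves (i).

\medskip\noindent{\bf Intersecting pairs.}
Fix $i\in S\cap V$. We claim that, started at a node $\pi$ of depth $D-j$, the
protocol accepts with probability at least $(u_\pi)_i-\theta^j$. This is clear
if $j=0$ or if the protocol accepts at $\pi$, because $(u_\pi)_i\le1$. In the
remaining case one player compresses a set that contains $i$. By induction and
\eqref{eq:compress}, the acceptance probability is at least
\[
\sum_v\lambda_v(v_i-\theta^{j-1})\ge(u_\pi)_i-\theta^j .
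\]
At the root this gives $A(S,V)\ge1/\sqrt n-\theta^D\ge1/(2\sqrt n)$, proving
(ii).

\medskip\noindent{\bf Disjoint pairs.}
Fix $V$. Lemma~\ref{lem:dict}, applied at each node where $b_\pi(V)>0$, gives
\[
\E_{S\sim\mu}[a_\pi(S)b_\pi(V)\Disj(S,V)]
\le3^{1-t}\E_{S\sim\mu}[\alpha_\pi(S)\beta_\pi(V)].
\]
The sum $\sum_\pi\alpha_\pi(S)\beta_\pi(V)$ is the expected number of nodes
visited. Each round continues with probability at most $\theta$, so this sum is
at most $100$. Summing over $\pi$ proves (iii).

\medskip\noindent{\bf Efficiency.}
The tree of dictionaries specifies the functions $a_\pi$ and takes
$\exp(O(t\log^2n))$ bits. The systems \eqref{eq:compress} and \eqref{eq:cert}
have coefficients of $O(\log n)$ bits. The first has at most $n+1$ constraints
besides nonnegativity, and the second has $n$ variables. We always take vertex
solutions, whose entries therefore have $\poly(n)$ bits. Evaluating $a_\pi(S)$
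requires solving at most $D$ such systems.

If $\mu$ is uniform on $m$ sets, the construction in Lemma~\ref{lem:dict}
solves at most $mJ$ systems per node and forms rational tensors with $n^{O(t)}$
entries. Slices can be rounded exactly by comparing squares, and the rounding
prevents bit lengths from compounding between stages. The total time is
$\poly(m,L)$. \qed

\subsection{From the protocol to a feature space}

\begin{corollary}\label{cor:features}
For every distribution $\mu$ on subsets of $[n]$, there is a family $\Phi$ of
at most $R=\exp(O(n^{1/4}\log^4(n/\delta)))$ functions on $2^{[n]}$ such that
every $V$ has some $P_V\in\operatorname{span}\Phi$ with
\[
\E_{S\sim\mu}\big[(P_V(S)-\Disj(S,V))^2\big]\le\delta .
\]
The family is specified by a string of $R$ bits, from which it can be evaluated
in time $\poly(R)$. If $\mu$ is uniform on $m$ sets, the string can be computed
in time $\poly(m,R)$.
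\end{corollary}

\begin{proof}
Let $\gamma=1/(2\sqrt n)$, let $T_d$ be the Chebyshev polynomial of degree $d$,
and put $p(a)=T_d(1+\gamma-a)/T_d(1+\gamma)$. Then $p(0)=1$ and $|p|\le1$ on
$[0,1]$. Since $T_d(1+\gamma)\ge\frac12(1+\sqrt\gamma)^d$, we can choose
$d=O(n^{1/4}\log(1/\delta))$ so that $|p|\le\delta/2$ on $[\gamma,1]$. Markov's
inequality for polynomials gives $|p'|\le2d^2$ on $[0,1]$. Hence
$(1-p(a))^2\le4d^2a$ on that interval.

Take $A$ from Theorem~\ref{thm:protocol} and let $P_V(S)=p(A(S,V))$. Treating
intersecting and disjoint sets separately, the mean squared error is at most
$\delta^2/4+1200d^23^{-t}$. This is at most $\delta$ for some even
$t=O(\log(n/\delta))$. Every $P_V$ lies in the span of the monomials of degree
at most $d$ in the functions $a_\pi$. There are at most $(L+1)^d$ of these, and
we let them form $\Phi$.
\end{proof}

\section{Agnostically learning conjunctions}

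\subsection{The algorithm}

Let $R$ be the bound in Corollary~\ref{cor:features} for the universe $[2n]$
and $\delta=(\eps/3)^2$.
\begin{enumerate}
\item Draw $m=O(R/\eps^2)$ examples $(x^j,y^j)$.
\item Construct $\Phi$ for the uniform distribution on the list
$S(x^1),\dots,S(x^m)$.
\item By linear programming, find $P\in\operatorname{span}\Phi$ minimizing
$\sum_j|P(S(x^j))-y^j|$.
\item Output $h(x)=\one[P(S(x))\ge\tau]$, with $\tau$ chosen to minimize the
empirical error.
\end{enumerate}
Steps 3 and 4 are the regression procedure of \cite{KKMS}, applied to our
features.

\subsection{Proofs of Theorem \ref{thm:learn} and Corollary \ref{cor:dnf}}

\noindent{\bf Efficiency.}
Each step takes time $\poly(m,R)=\exp(O(n^{1/4}\log^4(n/\eps)))$, as does
evaluating $h$.

\medskip\noindent{\bf Correctness.}
Fix an optimal conjunction, and let $e$ be its empirical error. By
Corollary~\ref{cor:features} and Cauchy--Schwarz, some member of
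$\operatorname{span}\Phi$ has average absolute error at most $e+\eps/3$ on the
sample. The same therefore holds for $P$. A uniformly random threshold in
$[0,1]$ misclassifies $(x,y)$ with probability at most $|P(S(x))-y|$. So $h$
has empirical error at most $e+\eps/3$.

Although $\Phi$ depends on the sample, it is one of at most $2^R$ families
fixed in advance. Each family gives a class of threshold functions of VC
dimension at most $R+1$. Apply the VC uniform convergence theorem to each class
with failure probability $2^{-R}/10$. For a suitable $m=O(R/\eps^2)$, with
probability at least $0.9$ every hypothesis in these classes has true error
within $\eps/3$ of its empirical error. By Hoeffding's inequality,
$e\le\mathsf{opt}+\eps/3$ with probability at least $0.9$. When both events
hold, $h$ has error at most $\mathsf{opt}+\eps$. This proves
Theorem~\ref{thm:learn}. \qed

\begin{proof}[Proof of Corollary \ref{cor:dnf}]
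We use the standard reduction by boosting. Fix an $s$-term DNF and any
distribution, and let $p$ be the probability that the DNF is true. If
$p\ge\frac12+\frac1{4s}$, the empty conjunction has error at most
$\frac12-\frac1{4s}$. Otherwise some term is true with probability at least
$p/s$, and its error is at most $(1-1/s)p\le\frac12-\frac1{4s}$. So
Theorem~\ref{thm:learn} with excess error $1/(8s)$ is a weak learner with
advantage $1/(8s)$ under every distribution. Boosting \cite{Fre} turns it into
a strong learner with polynomial overhead.
\end{proof}

\section{A $2^{\tilde O(k^{1/4})}$-query tolerant junta tester}\label{sec:test}

Until Section~\ref{sec:together} we work with $n\ge k$ variables and allow
polylogarithmic dependence on $n$ in the exponent. At the end we take
$n=\poly(k/\eps)$.

\subsection{Approximating containment}

We first replace $n^{1/4}$ by $k^{1/4}$, using a conditioning argument in the
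style of \cite{BFS}.

\begin{lemma}\label{lem:rank}
Let $\mu$ be a distribution on subsets of $[n]$, and let $\nu$ be a
distribution on subsets of size at most $k$. There is a matrix $B(S,U)$ of rank
at most $r=\exp(O(k^{1/4}\log^4(n/\delta)))$ with
$\E_{S\sim\mu,\,U\sim\nu}[(B(S,U)-\phi_U(S))^2]\le\delta$.
\end{lemma}

\begin{proof}
Let $p(F)=\Pr_{U\sim\nu}[F\subseteq U]$ and
$K(F)=\{i:p(F\cup\{i\})>p(F)/2\}$. Since $\sum_ip(F\cup\{i\})\le kp(F)$, we
have $|K(F)|\le2k$.

Assign a subset $F\subseteq S$ to each $S$ as follows. Start with
$F=\emptyset$. While $p(F)>\delta$ and $S\not\subseteq K(F)$, add the least
element of $S\setminus K(F)$ to $F$. Each addition at least halves $p(F)$.
Grouping the sets $S$ by their final $F$ therefore gives at most
$(n+1)^{\lceil\log_2(1/\delta)\rceil}$ groups.

On a group with $p(F)\le\delta$, put $B=0$. The error there is at most
$\delta$, because $S\subseteq U$ implies $F\subseteq U$. On any other group,
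every $S$ lies in $K(F)$, so $\phi_U(S)=\Disj(S,K(F)\setminus U)$. This is
disjointness on a universe of at most $2k$ elements. Apply
Corollary~\ref{cor:features} to $\mu$ conditioned on the group, ignoring groups
of probability zero. The rank of $B$ is at most the sum of the ranks of its
groups of rows.
\end{proof}

A tester cannot apply an arbitrary function of $S$ to the Fourier spectrum of
$g$. It can apply $\phi_W$, which amounts to computing $E_Wg$. So we next show
that these functions suffice as features, by the determinant argument familiar
from linear bandits \cite{DHK}.

\begin{lemma}\label{lem:span}
For every $\mu$ there is a list of at most
$\exp(O(k^{1/4}\log^4(n/\delta)))$ sets $W_j$ such that every $U$ with
$|U|\le k$ has coefficients $c_j\in[-1,1]$ with
$\E_\mu[(\phi_U-\sum_jc_j\phi_{W_j})^2]\le\delta$.
\end{lemma}

\begin{proof}
Represent $\phi_U$ by the vector $w_U=(\sqrt{\mu(S)}\,\phi_U(S))_S$, whose norm
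is at most $1$. Start with an empty list. For the current list, let
$G=I+\sum_jw_{W_j}w_{W_j}^{\mathsf T}$. The ridge regression identity says that
\[
w_U^{\mathsf T}G^{-1}w_U
=\min_c\Big(\Big\|w_U-\sum_jc_jw_{W_j}\Big\|^2+\|c\|^2\Big).
\]
As long as this exceeds $\delta$ for some $U$ with $|U|\le k$, append that $U$
to the list. If the process stops, the minimizers $c$ are the required
coefficients. Each step multiplies $\det G$ by
$1+w_U^{\mathsf T}G^{-1}w_U>1+\delta$.

Suppose the list reaches length $\ell\ge1$. Apply Lemma~\ref{lem:rank} with
error $\delta/4$ and with $\nu$ uniform on the list, and let $r$ be its rank
bound. By the Eckart--Young theorem, the eigenvalues of $G-I$ other than the
$r$ largest sum to at most $\ell\delta/4$. Every eigenvalue of $G-I$ is at most
$\ell$. Hence
\[
\ell\delta/2\le\ell\ln(1+\delta)\le\ln\det G\le r\ln(1+\ell)+\ell\delta/4 .
\]
Since $\ln(1+\ell)\le\sqrt\ell$, this forces $\ell\le(4r/\delta)^2$.
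\end{proof}

Finally, we make the approximation exact on the subsets of $U$. The device is
the one used by Bazzi \cite{Baz} and Razborov \cite{Raz} to construct
sandwiching polynomials for DNFs.

\begin{lemma}\label{lem:onesided}
There is a bound $R=\exp(O(k^{1/4}\log^4(n/\delta)))$ such that the following
holds for every $\mu$. There are a family $\W$ of at most $R$ subsets of $[n]$
and, for each $U$ with $|U|\le k$, a function
$h_U=\sum_{W\in\W}c_{U,W}\phi_W$ with $\sum_W|c_{U,W}|\le R$, such that
\begin{enumerate}
\item[(a)] $h_U(S)=1$ for every $S\subseteq U$;
\item[(b)] $\E_\mu[(h_U-\phi_U)^2]\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S_{<i}=S\cap\{1,\dots,i-1\}$. Considering the least element of
$S\setminus U$ shows that
\[
\phi_U(S)=1-\sum_{i\notin U}\one[i\in S]\,\phi_U(S_{<i}).
\]
For each $i$, apply Lemma~\ref{lem:span} with error $\delta/n^2$ to the
distribution of $S_{<i}$. Let $\psi_{U,i}$ be the resulting approximation to
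$\phi_U$, and define
\[
h_U(S)=1-\sum_{i\notin U}\one[i\in S]\,\psi_{U,i}(S_{<i}).
\]
If $S\subseteq U$ then every term of the sum vanishes, which gives (a). The
triangle inequality in $L^2(\mu)$ gives (b). To put $h_U$ in the required form,
note that $1=\phi_{[n]}$ and
\[
\one[i\in S]\,\phi_W(S_{<i})=\phi_{W'}(S)-\phi_{W'\setminus\{i\}}(S),
\qquad\text{where }W'=W\cup\{i,\dots,n\}.
\]
If each of the $n$ lists has length at most $\ell$, we may take $R=1+2n\ell$.
\end{proof}

\subsection{Estimating many correlations at once}

Fix $g:\bits^n\to[-1,1]$, given by a sampler. For $h=\sum_Wc_W\phi_W$, write
\[
T_hg=\sum_Wc_WE_Wg=\sum_Sh(S)\hat g(S)\chi_S .
\]

\begin{lemma}\label{lem:estimate}
Let $|\W|\le R$. Suppose we are given at most $2^n$ functions
$h=\sum_{W\in\W}c_W\phi_W$, each with $\sum_W|c_W|\le R$. With
$\poly(R,n,1/\eps,\log(1/\beta))$ calls to the sampler, we can estimate all the
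values $\|T_hg\|_1$ to within $\pm\eps$, except with probability $\beta$.
\end{lemma}

\begin{proof}
Draw $N=O(R^2(n+\log(1/\beta))/\eps^2)$ uniform points $x^j$. We have
$|T_hg|\le R$ pointwise. By Hoeffding's inequality and a union bound, except
with probability $\beta/2$ the average of $|T_hg(x^j)|$ is within $\eps/2$ of
$\|T_hg\|_1$ for every given $h$.

To sample $E_Wg(x^j)$, rerandomize the coordinates of $x^j$ outside $W$ and
call the sampler. With $O(R^2\log(NR/\beta)/\eps^2)$ calls per pair $(j,W)$,
all these values are estimated to within $\eps/(2R)$, except with probability
$\beta/2$. They determine every $T_hg(x^j)$ to within $\eps/2$.
\end{proof}

\subsection{The testing algorithm}

Let $R$ be the bound in Lemma~\ref{lem:onesided} for $\delta=\eps^2/2$. Put
\[
\xi=\frac{\eps^2}{2(R+1)^2},\qquad Q=\lceil2n/\xi^2\rceil,\qquad
\beta=\frac1{20Q}.
\]
Initialize $\mu$ to the uniform distribution on subsets of $[n]$. Repeat the
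following at most $Q$ times, and output $0$ if no round halts.

\begin{enumerate}
\item Find $\W$ and functions $h_U$ as in Lemma~\ref{lem:onesided} for the
current $\mu$. This uses no queries.
\item By Lemma~\ref{lem:estimate}, compute $\pm\eps$ estimates $\gamma_U$ of
$\|T_{h_U}g\|_1$ for all $|U|\le k$. Let $U^*$ maximize $\gamma_U$.
\item By Lemma~\ref{lem:estimate}, compute a $\pm\eps$ estimate $\gamma$ of
$\|E_{U^*}g\|_1$. If $\gamma\ge\gamma_{U^*}-3\eps$, halt and output $\gamma$.
\item Otherwise let $\ell=(h_{U^*}-\phi_{U^*})^2/(R+1)^2$. Replace $\mu$ by the
distribution $\mu'$ proportional to $\mu(S)e^{\xi\ell(S)}$.
\end{enumerate}

\subsubsection{Efficiency}

There are at most $Q=\poly(R,n,1/\eps)$ rounds. By Lemma~\ref{lem:estimate},
the total number of calls to the sampler is
\begin{equation}\label{eq:calls}
\poly(R,n,1/\eps)=\exp(O(k^{1/4}\log^4(n/\eps))).
\end{equation}

\subsubsection{Correctness}

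\begin{lemma}\label{lem:correct}
With probability at least $0.9$, the output is within $4\eps$ of
$\corr(g,\J_k)$.
\end{lemma}

\begin{proof}
With probability at least $1-2Q\beta=0.9$, all the estimates are accurate.
Assume that they are.

\medskip\noindent\emph{A halting round is correct.}
By Lemma~\ref{lem:onesided}(a), $E_U(T_{h_U}g)=E_Ug$. Averaging does not
increase the $L_1$ norm, so for every $U$ with $|U|\le k$,
\[
\|E_Ug\|_1\le\|T_{h_U}g\|_1\le\gamma_{U^*}+\eps .
\]
If the algorithm halts in Step 3, it follows that
$\gamma\ge\corr(g,\J_k)-4\eps$. On the other side,
$\gamma\le\|E_{U^*}g\|_1+\eps\le\corr(g,\J_k)+\eps$.

\medskip\noindent\emph{Some round halts.}
Let $\mathcal P$ be the distribution that gives each nonempty $S$ probability
$\hat g(S)^2$ and puts the remaining mass on $\emptyset$. In a round that
reaches Step 4, we have $\|T_{h_{U^*}}g\|_1-\|E_{U^*}g\|_1>\eps$. Hence
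$\|T_{h_{U^*}}g-E_{U^*}g\|_2>\eps$. Since $\ell(\emptyset)=0$, Parseval's
identity gives
\[
\E_{\mathcal P}[\ell]=\frac{\|T_{h_{U^*}}g-E_{U^*}g\|_2^2}{(R+1)^2}>2\xi .
\]
In contrast, Lemma~\ref{lem:onesided}(b) gives $\E_\mu[\ell]\le\xi$. The
function $\ell$ takes values in $[0,1]$, so by Hoeffding's lemma,
\[
\KL(\mathcal P\|\mu')-\KL(\mathcal P\|\mu)
=-\xi\E_{\mathcal P}[\ell]+\ln\E_\mu[e^{\xi\ell}]
\le-2\xi^2+\xi^2+\xi^2/8\le-\xi^2/2 .
\]
The divergence starts at no more than $n\ln2$ and is never negative. So fewer
than $Q$ rounds reach Step 4.
\end{proof}

\subsection{Putting it all together: Proof of Theorem \ref{thm:test}}
\label{sec:together}

Run the testing algorithm on the function $g$ from Fact~\ref{fact:oracles}. Pad
$g$ with dummy variables so that it has a fixed number $n'=\poly(k/\eps)$ of
variables, with $n'\ge\max(k,2)$. By \eqref{eq:calls}, the algorithm makes
$q=\exp(O(k^{1/4}\log^4(k/\eps)))$ calls to the sampler. The expected number of
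queries to $f$ is $q\cdot\poly(k/\eps,\log q)$, which has the same form. Abort
if the number of queries exceeds ten times this bound.

By Fact~\ref{fact:oracles}, Lemma~\ref{lem:correct} and Markov's inequality,
with probability at least $0.7$ we obtain a value $\gamma$ with
$|\gamma-\corr(f,\J_k)|\le6\eps$. Then $(1-\gamma)/2$ is within $3\eps$ of
$\dist(f,\J_k)$. Replacing $\eps$ by $\eps/3$ completes the proof. \qed

\end{document}
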